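\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[Factorizations and the Howe--Moore property]{Length-preserving factorizations and the Howe--Moore property for groups acting on buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} For a simple algebraic group over a local field, the theorem of Howe and Moore gives the decay of matrix coefficients of unitary representations. We determine which Weyl-transitive groups on thick locally finite buildings of irreducible type have this property, with no lower bound on the thickness and no use of property (T). In particular, a simple complete Kac--Moody group of indefinite type over any finite field has the Howe--Moore property if and only if all proper standard parabolic subgroups of its Weyl group are finite. The proof turns length-preserving factorizations in the Weyl group into a polynomial decay estimate valid in every unitary representation of the Hecke algebra. We also show that, for other types, decay can fail even when no parabolic subgroup obstructs it.

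\tableofcontents

\section{Introduction}

Let $G=\mathrm{SL}_n(F)$ for a local field $F$ or, more generally, let $G$ be the group of $F$-points of an isotropic, simply connected, almost simple algebraic group. Howe and Moore \cite{HM} showed that a unitary representation $\pi$ of $G$ without non-zero invariant vectors satisfies
\begin{equation}\label{C0}
\lim_{g\to\infty}\langle \pi(g)\xi,\eta\rangle=0\qquad\text{for all vectors }\xi,\eta .
\end{equation}
A representation satisfying Eq.(\ref{C0}) is called $C_0$. A locally compact group has the \emph{Howe--Moore property} if all its unitary representations without non-zero invariant vectors are $C_0$. For such a group, every ergodic action preserving a probability measure is mixing.

For a long time the known non-algebraic examples were groups acting on trees, doubly transitively on the boundary \cite{LM,BM}. See \cite{Cio} for a common treatment of the two families and \cite{CCLTV} for general background. Both the $p$-adic groups and the tree groups act on buildings of affine type. This raises the problem of deciding the Howe--Moore property for groups acting on other buildings, above all for complete Kac--Moody groups over finite fields.

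There is one evident obstruction: a proper open subgroup of a group with the Howe--Moore property is compact. Applied to parabolic subgroups, this forces an infinite Weyl group to be \emph{minimal non-spherical}, that is, irreducible affine or compact hyperbolic. Caprace and Marquis \cite{CM} proved that, for Kac--Moody groups of these types, all proper open subgroups are indeed compact.

Decay of coefficients in compact hyperbolic type was recently obtained by Caprace and Thom \cite{CT}. They work with the Iwahori--Hecke algebra and a spectral criterion for amenability of representations. They combine this with Kazhdan's property (T), which they establish under conditions on the thickness of the building. To our knowledge, the problem has remained open for groups that are not known to have property (T), such as many Kac--Moody groups over small fields.

The main goal of this paper is to solve the problem for every thickness. Let $G$ be a totally disconnected locally compact group acting Weyl-transitively, with compact open stabilizers, on a thick locally finite building whose Weyl group $W$ is infinite and irreducible. We prove in Theorem \ref{main} that
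\begin{equation}\label{intro-main}
G\text{ has the Howe--Moore property}\iff
\begin{cases}
W\text{ is minimal non-spherical, and}\\
G\text{ has no proper open subgroup of finite index.}
\end{cases}
\end{equation}

We use a standard fact, also used by Kang and McCallum \cite{KM} for zeta functions of buildings: a length-preserving factorization in $W$ gives a factorization of operators in every representation of the Hecke algebra. For affine groups of rank two, they factor $W$ into finite sets and the powers of two straight elements. A hyperbolic Weyl group grows exponentially, so it has no factorization of that shape. We let the factors vary in a finite set of elements of full support. The resulting products of operators need not tend to zero in norm. However, in minimal non-spherical type we obtain
\begin{equation}\label{intro-rate}
\|m_w(1-p_s)\|\le \big(2\lfloor \ell(w)/L\rfloor\big)^{-1/(12L+2)}\qquad(\ell(w)\ge L).
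\end{equation}
Here $m_w$ is the normalized Hecke operator of $w$, the operator $p_s$ is the projection on the fixed vectors of $m_s$, and $L$ depends only on $W$. The bound is independent of the representation and of the thickness, and it takes the place of a spectral gap.

We use several ideas from elsewhere. The passage from vectors fixed by a chamber stabilizer to all vectors follows \cite{CT}. The strong convergence of a quasi-periodic product of orthogonal projections is a theorem of Sakai \cite{Sak}. The argument that gives the rate in Eq.(\ref{intro-rate}) is adapted from the analysis of greedy algorithms by DeVore and Temlyakov \cite{DT,Tem}; see also \cite{BK} for its use with projections. Our counterexample rests on the divergent products of projections found by Paszkiewicz \cite{Pas} and by Kopeck\'a and M\"uller \cite{KoM}.

Section 2 recalls factorizations, Hecke algebras and Weyl-transitive groups. We prove Eq.(\ref{intro-rate}) in Section 3 and deduce Eq.(\ref{intro-main}) in Section 4. Section 5 treats the remaining Co\-xe\-ter types. There we prove decay along straight elements, and we construct a representation which is not $C_0$ although it is $C_0$ on every minimal non-compact parabolic subgroup.

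\section{Hecke algebras and Weyl-transitive groups}

\subsection{Length-preserving factorizations}
Let $(W,S)$ be a Coxeter system with $S$ finite and with length function $\ell$. For $J\subset S$, let $W_J$ be the subgroup generated by $J$. We call $J$, or $W_J$, \emph{minimal non-spherical} if $W_J$ is infinite and $W_I$ is finite for all $I\subsetneq J$.

The \emph{support} of $w\in W$ is the set of letters in a reduced word for $w$. We call $w$ \emph{sincere} if its support is $S$, and \emph{straight} if $\ell(w^k)=k\ell(w)$ for all $k\ge0$. A factorization of $w$ is \emph{length-preserving} if the lengths of the factors add up to $\ell(w)$.

For an integer $L\ge1$, let $n_L(w)$ be the largest $n\ge 0$ for which there is a length-preserving factorization
\begin{equation}\label{fact}
w=v\,w_n\cdots w_1,\qquad w_i\text{ sincere},\quad \ell(w_i)\le L .
\end{equation}
There is no condition on $v$.

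\begin{lemma}\label{blocks}
Suppose that $W$ is minimal non-spherical, and let $L$ exceed the length of every element of every $W_I$ with $I\subsetneq S$. Then $n_L(w)\ge\lfloor \ell(w)/L\rfloor$ for all $w\in W$.
\end{lemma}
\begin{proof}
Every element of length $L$ is sincere. Cut a reduced word for $w$ into pieces of length $L$, starting from the right.
\end{proof}

\subsection{Hecke algebras}\label{hecke}
Fix real numbers $q_s\ge2$ for $s\in S$, equal on conjugate generators. For a reduced word $w=s_1\cdots s_n$, put $q_w=q_{s_1}\cdots q_{s_n}$. The Hecke algebra $H_q(W,S)$ has a basis $\{e_w\}_{w\in W}$ with
$$(e_s+1)(e_s-q_s)=0,\qquad e_ve_w=e_{vw}\ \text{ if }\ \ell(vw)=\ell(v)+\ell(w).$$
A representation $\rho$ by bounded operators on a Hilbert space is \emph{unitary} if every $\rho(e_s)$ is self-adjoint. Given such a representation, set
$$m_w=\frac{\rho(e_w)}{q_w},\qquad p_s=\frac{1+\rho(e_s)}{1+q_s}.$$
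In the terminology of \cite{KM}, $p_s$ is the twisted Poincar\'e series of $W_{\{s\}}$, evaluated at $1$ and normalized. By the quadratic relation, $p_s$ is an orthogonal projection and
\begin{equation}\label{ms}
m_s=p_s-q_s^{-1}(1-p_s).
\end{equation}
Hence every $m_w$ is a contraction, and Eq.(\ref{fact}) gives $m_w=m_vm_{w_n}\cdots m_{w_1}$.

A vector is \emph{invariant} if it is fixed by every $p_s$. Let $p$ be the orthogonal projection on the invariant vectors. Then $m_wp=p$, and $\ker p$ is the closed span of the ranges of the operators $1-p_s$.

\subsection{Groups acting on buildings}\label{setting}
We refer to \cite{AB} for buildings. Let $X$ be the set of chambers of a thick locally finite building of type $(W,S)$, with Weyl distance $\delta:X\times X\to W$. Let $G$ be a totally disconnected locally compact group acting on $X$, preserving $\delta$, with compact open chamber stabilizers. We assume that the action is \emph{Weyl-transitive}: for each $w$, the group $G$ is transitive on the pairs $(x,y)$ with $\delta(x,y)=w$. Every strongly transitive action is Weyl-transitive.

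Fix a chamber $c$ with stabilizer $B$. The double cosets of $B$ are the sets
$$BwB=\{g\in G:\delta(c,gc)=w\}.$$
They are compact and open, so $g\in BwB$ tends to infinity if and only if $\ell(w)$ does. A panel of type $s$ has $q_s+1$ chambers, where $q_s\ge2$ by thickness. There are $q_w$ chambers $x$ with $\delta(c,x)=w$.

The standard parabolic subgroup $P_J=BW_JB$ is the stabilizer of the $J$-residue of $c$. It is open, and it is compact exactly when $W_J$ is finite. For $J\neq\emptyset$ it is generated by the subgroups $P_{\{s\}}$ with $s\in J$.

Let $\pi$ be a unitary representation of $G$ on $\cH$, always assumed to be strongly continuous. On the space $\cH^B$ of $B$-fixed vectors, put
$$\rho(e_w)\xi=\sum_{gB\subset BwB}\pi(g)\xi .$$
Suppose that $\ell(vw)=\ell(v)+\ell(w)$. Then $\delta(c,z)=vw$ if and only if there is a chamber $x$ with $\delta(c,x)=v$ and $\delta(x,z)=w$, and this $x$ is unique. So $\rho(e_v)\rho(e_w)=\rho(e_{vw})$. Moreover, $p_s$ is the average over $P_{\{s\}}$, which is the orthogonal projection on the $P_{\{s\}}$-fixed vectors.

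Thus $\rho$ is a unitary representation of $H_q(W,S)$, and its invariant vectors are the $G$-invariant vectors of $\pi$. Finally,
\begin{equation}\label{coeff}
\langle\pi(g)\xi,\eta\rangle=\langle m_w\xi,\eta\rangle\qquad\text{for }g\in BwB\text{ and }\xi,\eta\in\cH^B .
\end{equation}

\section{Decay of Hecke operators}

\subsection{The estimate}
In this section $(W,S)$ is arbitrary and $\rho$ is any unitary representation of $H_q(W,S)$. Our aim is the following theorem.

\begin{theorem}\label{decay}
If $n=n_L(w)\ge1$, then
$$\|m_w(1-p_s)\|\le(2n)^{-1/(12L+2)}\qquad\text{for all }s\in S.$$
\end{theorem}

Together with Lemma \ref{blocks}, this gives Eq.(\ref{intro-rate}). It also has the following consequence.

\begin{corollary}\label{strong}
For fixed $L$, the operators $m_w$ tend strongly to $p$ as $n_L(w)\to\infty$. If $W$ is minimal non-spherical, they tend strongly to $p$ as $\ell(w)\to\infty$.
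\end{corollary}
\begin{proof}
We have $m_wp=p$. By the theorem, $m_w\xi\to0$ for $\xi$ in a dense subspace of $\ker p$. The $m_w$ are contractions, so this holds on all of $\ker p$. The last statement follows from Lemma \ref{blocks}.
\end{proof}

\subsection{The effect of one factor}
We first compare the distance that a vector travels with the norm that it loses.

\begin{lemma}\label{one}
Let $\ell(w)\le L$ and let $\xi$ be a vector. There is a number $b\ge0$ with the following properties.
\begin{enumerate}
\item $b^2\le 3L\,(\|\xi\|^2-\|m_w\xi\|^2)$.
\item $\|(1-p_s)\xi\|\le b$ for every $s$ in the support of $w$.
\item $m_w\xi-\xi$ is a finite sum of vectors, each annihilated by some $p_s$, whose norms add up to $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a reduced word $w=t_l\cdots t_1$. Put
$$\zeta_0=\xi,\qquad \zeta_j=m_{t_j}\zeta_{j-1},\qquad d_j=\|\zeta_j-\zeta_{j-1}\|,\qquad b=d_1+\cdots+d_l.$$
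For $t=t_j$, Eq.(\ref{ms}) gives
$$\zeta_j-\zeta_{j-1}=-(1+q_t^{-1})(1-p_t)\zeta_{j-1},\qquad
\|\zeta_{j-1}\|^2-\|\zeta_j\|^2=(1-q_t^{-2})\|(1-p_t)\zeta_{j-1}\|^2 .$$
The first identity proves (3). The two identities together give
\begin{equation}\label{step}
d_j^2=\frac{q_t+1}{q_t-1}\big(\|\zeta_{j-1}\|^2-\|\zeta_j\|^2\big)\le3\big(\|\zeta_{j-1}\|^2-\|\zeta_j\|^2\big).
\end{equation}
Summing over $j$ and using $b^2\le L\sum_j d_j^2$ proves (1). If $s=t_j$, then
$$\|(1-p_s)\xi\|\le\|\xi-\zeta_{j-1}\|+\|(1-p_s)\zeta_{j-1}\|\le (d_1+\cdots+d_{j-1})+d_j,$$
which proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{decay}}
Fix a factorization as in Eq.(\ref{fact}). Let $\xi_0=(1-p_s)\eta$ with $\|\eta\|\le1$, and let $\xi_{i+1}=m_{w_{i+1}}\xi_i$ for $0\le i<n$. Let $b_i$ be the number given by Lemma \ref{one} for $w_{i+1}$ and $\xi_i$. Put
$$a_i=\|\xi_i\|^2,\qquad \sigma_i=1+b_0+\cdots+b_{i-1},\qquad \beta=\frac1{3L}.$$

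By Lemma \ref{one}(3), $\xi_i$ is a finite sum of vectors $\zeta$, each annihilated by some $p_t$, whose norms add up to at most $\sigma_i$. Since $w_{i+1}$ is sincere, Lemma \ref{one}(2) applies to every $t\in S$. So each of these vectors satisfies
$$|\langle\zeta,\xi_i\rangle|=|\langle\zeta,(1-p_t)\xi_i\rangle|\le b_i\|\zeta\|.$$
Adding up, we obtain
\begin{equation}\label{nash}
a_i\le\sigma_ib_i .
\end{equation}

We use this inequality twice. First, Lemma \ref{one}(1) and the inequality $1-\beta x\le(1+x)^{-\beta}$ for $x\ge0$ give
$$a_{i+1}\le a_i-\beta b_i^2\le a_i\Big(1-\beta\frac{b_i}{\sigma_i}\Big)\le a_i\Big(\frac{\sigma_i}{\sigma_{i+1}}\Big)^{\beta}.$$
Hence $a_n\sigma_n^\beta\le a_0\le1$. Second,
$$\sigma_{i+1}^2-\sigma_i^2\ge2\sigma_ib_i\ge2a_i\ge2a_n ,$$
so $\sigma_n^2\ge2na_n$. Combining the two bounds gives $a_n^{1+\beta/2}(2n)^{\beta/2}\le1$, that is,
$$a_n\le(2n)^{-\beta/(2+\beta)}=(2n)^{-1/(6L+1)}.$$
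Since $\|m_w\xi_0\|=\|m_v\xi_n\|\le a_n^{1/2}$, the theorem follows. \qed

\subsection{Absence of a spectral gap}
The factor $1-p_s$ cannot be replaced by $1-p$ in Theorem \ref{decay}. This can be seen from the reflection representation twisted by a phase. The example is not used later.

Let $S=\{1,2,3\}$, and let all products of two distinct generators have order $6$. This type is compact hyperbolic and occurs for Kac--Moody groups. Take all parameters equal to $q$, with $2\le q\le9$. Then $\kappa=\sqrt{3q}/(q+1)$ lies in $(\frac12,1)$. The Hermitian matrix
$$\begin{pmatrix}1&-\kappa&-\kappa e^{-i\theta}\\-\kappa&1&-\kappa\\-\kappa e^{i\theta}&-\kappa&1\end{pmatrix}$$
has determinant $1-3\kappa^2-2\kappa^3\cos\theta$, which is positive at $\theta=\pi$ and negative at $\theta=0$. When the determinant is positive, the matrix is the Gram matrix of a basis $v_1,v_2,v_3$ of $\C^3$. Put $\rho(e_s)=q-(q+1)v_sv_s^*$.

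For $s\ne t$, the operator $\rho(e_s)\rho(e_t)$ has trace $q$ and determinant $q^2$ on the plane spanned by $v_s$ and $v_t$. Its cube there is therefore $-q^3$. On the orthogonal line both generators act by $q$. So the braid relations hold, and $\rho$ is a unitary representation with $p=0$.

As the determinant decreases to $0$, so does the least eigenvalue of $\sum_s(1-p_s)=\sum_s v_sv_s^*$. A direct sum of such representations therefore has $p=0$ and $\|m_w\|=1$ for all $w$.

\section{The Howe--Moore property}

Throughout this section, $G$ and $X$ are as in \S\ref{setting}.

\subsection{Weakly mixing representations}
A unitary representation $\pi$ on $\cH$ is \emph{weakly mixing} if it has no non-zero finite-dimensional subrepresentation. Let $\Pi$ be the representation
$$\Pi(g)A=\pi(g)A\pi(g)^*$$
on the Hilbert--Schmidt operators of $\cH$. If $\pi$ is weakly mixing, then $\Pi$ has no invariant vector $A\ne0$. Indeed, an eigenspace of $A^*A$ for a non-zero eigenvalue would be a finite-dimensional subrepresentation.

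\begin{lemma}\label{square}
Let $g_k\in Bw_kB$. If the Hecke operators $m_{w_k}$ of $\Pi$ tend weakly to $0$, then $\pi(g_k)$ tends weakly to $0$.
\end{lemma}
\begin{proof}
Let $E$ be the orthogonal projection on a finite-dimensional $B$-invariant subspace of $\cH$. It is a $B$-fixed vector of $\Pi$. For unit vectors $\xi,\eta$ in the range of $E$, Eq.(\ref{coeff}) gives
$$|\langle\pi(g_k)\xi,\eta\rangle|^2\le\|E\pi(g_k)E\|_{HS}^2=\langle\Pi(g_k)E,E\rangle=\langle m_{w_k}E,E\rangle\longrightarrow0 .$$
Since $B$ is compact, the union of these subspaces is dense in $\cH$.
\end{proof}

Applying Corollary \ref{strong} to $\Pi$, we obtain the following result, valid in every type.

\begin{proposition}\label{mixing}
Let $\pi$ be weakly mixing and let $g_k\in Bw_kB$. If $n_L(w_k)\to\infty$ for some fixed $L$, then $\pi(g_k)$ tends weakly to $0$.
\end{proposition}

\subsection{Open subgroups}
We need two facts about open subgroups.

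\begin{lemma}\label{open}
Suppose that $W$ is infinite.
\begin{enumerate}
\item If $O\le G$ is open of infinite index, then $\ell^2(G/O)$ is weakly mixing.
\item No open normal subgroup of $G$ is compact.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The projection on a finite-dimensional subrepresentation has constant diagonal in the standard basis, and it has finite trace. So it is zero.

(2) Let $N$ be open and normal. All orbits of $N$ on $X$ have the same cardinality, because $G$ is transitive on $X$. The group $B$ has an orbit of size $q_w\ge2^{\ell(w)}$ for each $w$. Hence $N$ has an orbit of size at least $2^{\ell(w)}/[B:B\cap N]$ for each $w$. Thus the orbits of $N$ are infinite, and $N$ is not compact.
\end{proof}

\subsection{The main theorem}
We use the following theorem of Deodhar \cite{Deo}: if $W$ is infinite and irreducible, then $W_J$ has infinite index in $W$ for every $J\subsetneq S$.

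\begin{theorem}[Howe--Moore theorem for Weyl-transitive groups]\label{main}
Let $G$ be as in \S\ref{setting}, with $W$ infinite and irreducible. The following are equivalent.
\begin{enumerate}
\item $W$ is minimal non-spherical.
\item Every weakly mixing unitary representation of $G$ is $C_0$.
\item Every open subgroup of $G$ is compact or has finite index.
\end{enumerate}
Moreover, $G$ has the Howe--Moore property if and only if these conditions hold and $G$ has no proper open subgroup of finite index.
\end{theorem}
\begin{proof}
Lemma \ref{blocks} and Proposition \ref{mixing} show that (1) implies (2).

Assume (2), and let $O$ be open of infinite index. By Lemma \ref{open}(1), $\ell^2(G/O)$ is $C_0$. The indicator function of $O$ is one of its coefficients, so $O$ is compact. This proves (3).

Assume (3), and let $J\subsetneq S$. An apartment meets $[W:W_J]=\infty$ different $J$-residues, so $P_J$ has infinite index. Hence $P_J$ is compact and $W_J$ is finite. This proves (1).

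Now suppose that $G$ has the Howe--Moore property. Then (2) holds. A proper open subgroup of finite index would give a non-trivial irreducible representation whose kernel has finite index. Since $G$ is not compact, that representation would not be $C_0$.

Conversely, suppose that (1)--(3) hold and that $G$ has no proper open subgroup of finite index. Consider a finite-dimensional unitary representation of $G$. Its kernel is open, because $G$ is totally disconnected and $\mathrm U(n)$ has no small subgroups. By Lemma \ref{open}(2) and condition (3), the kernel has finite index, so it is $G$. Therefore every representation without non-zero invariant vectors is weakly mixing, and it is $C_0$ by (2).
\end{proof}

\subsection{Kac--Moody groups and other consequences}
Let $A$ be an indecomposable generalized Cartan matrix of indefinite type. Let $G_A(\F_q)$ be the simply connected complete Kac--Moody group of Mathieu and Rousseau over the finite field $\F_q$, divided by the kernel of its action on the positive building. It satisfies the assumptions of \S\ref{setting} with all $q_s=q$. By a theorem of Marquis \cite{Mar}, it is a simple group.

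The Weyl group of a generalized Cartan matrix is finite exactly when the matrix has finite type. So Theorem \ref{main} gives the following.

\begin{corollary}
For every finite field $\F_q$, the group $G_A(\F_q)$ has the Howe--Moore property if and only if every proper principal submatrix of $A$ is of finite type.
\end{corollary}

Bekka and Valette \cite{BV} showed that a second countable locally compact group without property (T) has a weakly mixing representation with almost invariant vectors. The Haagerup property is the existence of a $C_0$ representation with almost invariant vectors. Hence we also have a dichotomy.

\begin{corollary}
If $W$ is minimal non-spherical and $G$ is second countable, then $G$ has property (T) or the Haagerup property.
\end{corollary}

\section{Other Coxeter types}

\subsection{Straight elements}
When $W$ is not minimal non-spherical, Proposition \ref{mixing} still gives decay in many directions. Suppose that $w$ is straight and sincere and that $g\in BwB$. Then $g^k\in Bw^kB$, and $n_L(w^k)\ge k$ for $L=\ell(w)$. This proves the following theorem.

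\begin{theorem}
Let $G$ be as in \S\ref{setting}, of any type. If $w$ is straight and sincere and $g\in BwB$, then $\pi(g^k)$ tends weakly to $0$ in every weakly mixing representation $\pi$.
\end{theorem}

By a theorem of Speyer \cite{Spe}, Coxeter elements of infinite irreducible Coxeter groups are straight, so the theorem applies to them.

\subsection{The parabolic obstruction}
The restriction of a $C_0$ representation to a closed non-compact subgroup is weakly mixing, since a unitary matrix of size $d$ has Hilbert--Schmidt norm $\sqrt d$. One can ask whether weak mixing on the non-compact parabolic subgroups is sufficient for decay. Under property (T), it is sufficient by a spectral gap argument in the spirit of \cite{CT}.

\begin{proposition}\label{gap}
Suppose that $P_J$ has property (T) for every minimal non-spherical $J\subset S$. If $\pi$ is weakly mixing on each of these subgroups, then $\pi$ is $C_0$.
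\end{proposition}
\begin{proof}
Let $L$ exceed the length of every element of every finite $W_I$. The support of an element $w$ of length $L$ contains a minimal non-spherical $J$. Suppose that $\|m_w\|=1$ in the representation $\Pi$. By Lemma \ref{one}, there are $B$-fixed unit vectors $\xi$ with $\|(1-p_s)\xi\|$ arbitrarily small for all $s\in J$. So $\Pi$ has almost invariant vectors for $P_J$, and hence a non-zero $P_J$-invariant vector. This contradicts weak mixing.

Thus $\|m_w\|<1$ for each of the finitely many elements of length $L$. Factoring into such elements shows that $\|m_w\|\to0$ as $\ell(w)\to\infty$. Now apply Lemma \ref{square}.
\end{proof}

Theorem \ref{main} removes property (T) from this statement when $W$ itself is minimal non-spherical. In general it cannot be removed. The rest of the paper is devoted to the following theorem.

\begin{theorem}\label{counter}
Let $G$ be as in \S\ref{setting}, where $|S|=8$ and $st$ has infinite order for all $s\ne t$ in $S$. Then $G$ has a unitary representation which is not $C_0$, although its restriction to $P_{\{s,t\}}$ is $C_0$ for all $s\neq t$. In particular, this representation is weakly mixing on every non-compact parabolic subgroup.
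\end{theorem}

Examples of such groups are the $G_A(\F_q)$ with $A$ of size $8$ and $a_{ij}a_{ji}\ge4$ for $i\ne j$.

For this $W$, a word is reduced if and only if adjacent letters are different. There are no braid relations, so any family of orthogonal projections $(p_s)_{s\in S}$ defines a unitary representation of $H_q(W,S)$ through Eq.(\ref{ms}). We first construct suitable projections and then pass to $G$.

\subsection{Moving a vector}
The next lemma is a form of the construction in \cite{Pas,KoM}. We include the proof.

\begin{lemma}\label{move}
For every $\epsilon>0$ there are a finite-dimensional Hilbert space $U$, orthonormal vectors $h,h'\in U$, self-adjoint operators $A,A'$ on $U$ with spectrum in $(0,1)$, and a finite product $\psi$ of copies of $A$ and $A'$, such that $\|\psi h-h'\|<\epsilon$.
\end{lemma}
\begin{proof}
It suffices to find $A$ and $A'$ with spectrum in $[0,1]$, since they can then be perturbed slightly.

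Choose $K$ with $\cos^K(\pi/2K)>1-\epsilon/3$, and put $\gamma=\epsilon/(6K)$. Let $U=\C h\oplus\C h'\oplus\C^K$, and let $A'$ be the projection on the plane $\C h\oplus\C h'$. For $1\le j\le K$, let $\Lambda_j$ be the projection on the line through
$$\cos(\pi j/2K)\,h+\sin(\pi j/2K)\,h',$$
and let $v_j$ be a unit vector of the plane orthogonal to that line. Then
$$\Lambda_K\cdots\Lambda_1h=\cos^K(\pi/2K)\,h'.$$

We choose numbers $\theta_j>0$ and integers $M_j\geq1$ in decreasing order of $j$, starting with $\theta_K=1/2$. Given $\theta_j$, choose $M_j$ with $(1-\theta_j^2)^{M_j}<\gamma$. If $j>1$, next choose $\theta_{j-1}\le\theta_j/2$ with $2M_j\theta_{j-1}^2<\gamma$.

Since $\sum_j\theta_j^2<1$, the matrix $(\delta_{ij}-\theta_i\theta_j\langle v_i,v_j\rangle)$ is positive. It is therefore the Gram matrix of vectors in $\C^K$. Adding these to the vectors $\theta_jv_j$ gives orthonormal vectors $\nu_1,\dots,\nu_K\in U$ with $A'\nu_j=\theta_jv_j$. Put $E_j=1-\sum_{i\le j}\nu_i\nu_i^*$. Then
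$$A'E_jA'=A'-\sum_{i\le j}\theta_i^2v_iv_i^* .$$
This contraction differs from the contraction $\Lambda_j+(1-\theta_j^2)v_jv_j^*$ by at most $\sum_{i<j}\theta_i^2<\gamma/M_j$ in norm. So $\|(A'E_jA')^{M_j}-\Lambda_j\|<2\gamma$, and
\begin{equation}\label{zeno}
\|(A'E_KA')^{M_K}\cdots(A'E_1A')^{M_1}h-h'\|<2\epsilon/3 .
\end{equation}

For an integer $R\ge2$, put $A=1-\sum_iR^{-2i}\nu_i\nu_i^*$. The operator $A^{R^{2j+1}}$ multiplies $\nu_i$ by a number at most $e^{-R}$ if $i\le j$, and by a number at least $1-1/R$ if $i>j$. So it tends to $E_j$ as $R\to\infty$. For large $R$, replacing each $E_j$ in Eq.(\ref{zeno}) by this power of $A$ gives the required product.
\end{proof}

We now imitate positive contractions by powers of straight elements of length two. Let $\C^9$ have the orthonormal basis $f_0$ and $f_s$, for $s\in S$. Let $Q$ be the projection on $\C f_0$. Let $p_s(\alpha)$ be the projection on the line through $\cos\alpha\,f_0+\sin\alpha\,f_s$, and define $m_s(\alpha)$ by Eq.(\ref{ms}).

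\begin{lemma}\label{imitate}
Let $s\ne t$ and $0<r<1$. There are angles $\alpha_N\in(0,\pi/2)$, defined for all large $N$, such that
$$\big(m_s(\alpha_N)m_t(\alpha_N)\big)^N\longrightarrow rQ\qquad\text{as }N\to\infty.$$
\end{lemma}
\begin{proof}
The real matrix $M(\alpha)=m_s(\alpha)m_t(\alpha)$ is continuous in $\alpha$, and
$$M(0)=Q+(q_sq_t)^{-1}(1-Q).$$
So, for small $\alpha$, it has a simple real eigenvalue $\mu(\alpha)$ with spectral projection $Q(\alpha)$. Both are continuous, with $\mu(0)=1$ and $Q(0)=Q$, and $\|M(\alpha)(1-Q(\alpha))\|\le1/2$.

The matrix $M(\alpha)$ is a contraction. By Eq.(\ref{ms}), a vector that it fixes is fixed by both $p_t(\alpha)$ and $p_s(\alpha)$. Hence $\mu(\alpha)<1$ for small $\alpha>0$. For large $N$, let $\alpha_N$ be the least positive solution of $\mu(\alpha)=r^{1/N}$. Then $\alpha_N\to0$, and $\|M(\alpha_N)^N-rQ(\alpha_N)\|\le2^{-N}$.
\end{proof}

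\begin{proposition}\label{projections}
There are orthogonal projections $(p_s)_{s\in S}$ on a Hilbert space $\cK$, a vector $\xi\in\cK$ and an infinite reduced word $t_1t_2\cdots$ with the following properties.
\begin{enumerate}
\item The ranges of $p_s$ and $p_t$ meet only in $0$ whenever $s\ne t$.
\item $\|m_{t_n}\cdots m_{t_1}\xi\|\ge1/2$ for all $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
For each $k\ge1$, apply Lemma \ref{move} with $\epsilon_k=2^{-k-1}$ to get $U_k,A_k,A_k',\psi_k$. Realize these spaces inside one Hilbert space
$$\cK_0=\bigoplus_{k\ge1}\C h_k\oplus\bigoplus_{k\ge1}F_k,\qquad U_k=\C h_k\oplus\C h_{k+1}\oplus F_k,$$
where the $h_k$ are unit vectors and $\|\psi_kh_k-h_{k+1}\|<\epsilon_k$. The spaces $U_k$ with $k$ of a given parity are mutually orthogonal. Put $\cK=\cK_0\otimes\C^9$.

Split $S$ into four ordered pairs, and assign them to the four families
$$(A_k)_{k\text{ odd}},\qquad(A'_k)_{k\text{ odd}},\qquad(A_k)_{k\text{ even}},\qquad(A'_k)_{k\text{ even}}.$$
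For each family, take an orthonormal basis $\{v\}$ of $\cK_0$ containing an eigenbasis of each of its operators. For both letters $s$ of the assigned pair, define
$$p_s=\sum_v vv^*\otimes p_s(\alpha_v),$$
with angles $\alpha_v\in(0,\pi/2)$ to be chosen.

A non-zero vector in the range of $p_s$ has a non-zero component in $\cK_0\otimes f_s$. A vector in the range of $p_t$ with $t\ne s$ has no such component. So (1) holds for every choice of angles.

Fix $k$, and let $(s,t)$ and $(s',t')$ be the pairs assigned to the families of $A_k$ and $A_k'$. Their four projections preserve $U_k\otimes\C^9$. By Lemma \ref{imitate}, we can choose $N$ and the angles of the eigenvectors of $A_k$ and $A'_k$ so that, on this subspace, the operators
$$(m_sm_t)^N\qquad\text{and}\qquad(m_{s'}m_{t'})^N$$
are as close as we wish to $A_k\otimes Q$ and $A_k'\otimes Q$. The choices for different $k$ involve different angles, so they do not interfere. Set all remaining angles equal to $\pi/4$.

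Replace $A_k$ by $(st)^N$ and $A_k'$ by $(s't')^N$ in $\psi_k$. With sufficiently good approximations, this gives a reduced word $u_k$ such that
$$\|m_{u_k}(h_k\otimes f_0)-h_{k+1}\otimes f_0\|<\epsilon_k .$$
The words $u_k\cdots u_1$ are also reduced. Let $\xi=h_1\otimes f_0$. Since all the operators are contractions,
$$\|m_{u_k}\cdots m_{u_1}\xi-h_{k+1}\otimes f_0\|<\epsilon_1+\cdots+\epsilon_k<1/2 .$$
Let $t_1,t_2,\dots$ be the letters of $\cdots u_2u_1$, read from the right. The norms in (2) are non-increasing in $n$, so (2) follows.
\end{proof}

The word just constructed contains every letter infinitely often, and $p=0$ in this representation. So the bound on the lengths of the sincere factors is essential in Corollary \ref{strong}.

\subsection{From the Hecke algebra to the group}
For our type, the incidence graph of the chambers and panels of $X$ is a tree. The next lemma is a version of the free product construction of operator-valued positive definite kernels; compare \cite{Boz}.

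\begin{lemma}\label{dilate}
For any orthogonal projections $(p_s)_{s\in S}$ on $\cK$, there are isometries $V_x$, for $x\in X$, from $\cK$ into a common Hilbert space, such that $V_x^*V_y=m_{\delta(x,y)}$.
\end{lemma}
\begin{proof}
A panel $\tau$ of type $s$ consists of one chamber nearest to $c$, called its parent, and $q_s$ other chambers, called its children. Each chamber other than $c$ is a child of exactly one panel. Choose vectors $z_y\in\C^{q_s}$, indexed by the children of $\tau$, with
$$\|z_y\|^2=1-q_s^{-2},\qquad\langle z_x,z_y\rangle=-q_s^{-1}-q_s^{-2}\quad(x\ne y).$$
They exist because the prescribed Gram matrix is $1+q_s^{-1}$ times a projection.

Put $\cK_\tau=\C^{q_s}\otimes\cK$, and work in $\cK\oplus\bigoplus_\tau\cK_\tau$. Let $V_c$ be the inclusion of $\cK$. If $y$ is a child of $\tau$ and $y'$ is its parent, define
$$V_y\eta=V_{y'}m_s\eta+z_y\otimes(1-p_s)\eta ,$$
where the last term lies in $\cK_\tau$. Thus $V_y$ has a component in $\cK_{\tau'}$ only if the minimal gallery from $c$ to $y$ crosses $\tau'$.

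We check the formula by induction on the sum of the distances from $c$ to $x$ and to $y$. It holds for $x=y=c$. Taking adjoints if necessary, assume that $y\ne c$ is at least as far from $c$ as $x$ is. Let $\tau$, $s$ and $y'$ be as above.

Suppose first that $x$ is not a child of $\tau$. Then $V_x$ has no component in $\cK_\tau$, and the minimal gallery from $x$ to $y$ passes through $y'$. Hence
$$V_x^*V_y=m_{\delta(x,y')}m_s=m_{\delta(x,y)}.$$
If $x$ is a child of $\tau$, then $V_x^*V_y=m_s^2+\langle z_x,z_y\rangle(1-p_s)$. This equals $1$ when $x=y$, and $m_s$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Apply Lemma \ref{dilate} to the projections of Proposition \ref{projections}. Let $\cH$ be the closed span of the ranges of the $V_x$. Since $G$ preserves $\delta$, the formula $\pi(g)V_x=V_{gx}$ defines a unitary representation on $\cH$. It is continuous because each vector $V_x\eta$ has an open stabilizer.

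We first show that $\pi$ is not $C_0$. Put $w_n=t_n\cdots t_1$ and $\xi_n=m_{w_n}\xi$. The norms $\|\xi_n\|$ decrease to a limit which is at least $1/2$, so $\|\xi_{n+1}-\xi_n\|\to0$ by Eq.(\ref{step}). The word $r_n=w_n^{-1}t_{n+1}w_n$ is reduced of length $2n+1$. Choose $g_n\in Br_nB$. Then $g_n\to\infty$, while
$$\langle\pi(g_n)V_c\xi,V_c\xi\rangle=\langle m_{r_n}\xi,\xi\rangle=\langle\xi_{n+1},\xi_n\rangle\longrightarrow\lim_n\|\xi_n\|^2\ge\frac14 .$$

Next let $J=\{s,t\}$ with $s\ne t$. Fix chambers $x$ and $y$, and let $x_0$ and $y_0$ be the chambers nearest to them in the $J$-residue of $c$. If $g\in P_J$ and $gy_0\ne x_0$, then
$$\delta(x,gy)=\delta(x,x_0)\,\delta(x_0,gy_0)\,\delta(y_0,y).$$
This factorization is length-preserving: the middle factor is a non-empty word in $J$, and any letters next to it lie outside $J$.

The outer factors do not depend on $g$. The middle factor tends to infinity in $W_J$ as $g$ tends to infinity in $P_J$. The group $W_J$ is minimal non-spherical, and by Proposition \ref{projections}(1) its Hecke algebra has no non-zero invariant vector in $\cK$. Corollary \ref{strong} now shows that
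$$V_x^*\pi(g)V_y=m_{\delta(x,gy)}\longrightarrow0$$
strongly. The ranges of the $V_x$ span a dense subspace of $\cH$, so the restriction of $\pi$ to $P_J$ is $C_0$.

Every non-compact parabolic subgroup contains a conjugate of some $P_{\{s,t\}}$, which gives the last assertion of the theorem.
\end{proof}

\end{document}
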